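\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\dd}{\,{\rm d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Five-point correlation and long gaps in the spectrum of flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Laplace eigenvalues of two-dimensional flat tori have Poissonian $n$-point correlations for every $n\le 5$, on average over any compact box of tori. Aistleitner, Blomer and Radziwi\l\l\ obtained this for $n=3$. It follows that almost every flat torus has infinitely many spectral gaps of at least $3.11$ times the mean spacing. The proof combines Ratner's theorem with an induction on scales that controls excursions into the cusp.
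\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Berry--Tabor conjecture in dimension two}
Berry and Tabor \cite{BT} predicted that the energy levels of a generic integrable system look locally like a Poisson process. For a flat two-dimensional torus these levels are the values at integer points of a positive definite form
$$q_{\bm\alpha}(m,n)=\alpha_1m^2+\alpha_2mn+\alpha_3n^2 .$$
Let $\Lambda_1\le\Lambda_2\le\dots$ be the numbers $\pi q_{\bm\alpha}(x)/\sqrt{4\alpha_1\alpha_3-\alpha_2^2}$, where $x$ runs over the non-zero vectors of $\Z^2$ modulo sign. Their mean spacing is one. For bounded intervals $I_2,\dots,I_n$ put
$$T_n(\bm\alpha;I_2,\dots,I_n;N)=\frac1N\#\big\{i_1,\dots,i_n\le N\text{ distinct}:\ \Lambda_{i_j}-\Lambda_{i_1}\in I_j\text{ for }2\le j\le n\big\}.$$
One expects that $T_n\to|I_2|\cdots|I_n|$ for every $n$ and almost every $\bm\alpha$ with respect to
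$${\rm d}\mu_{\rm hyp}=(4\alpha_1\alpha_3-\alpha_2^2)^{-3/2}\dd\alpha_1\dd\alpha_2\dd\alpha_3 .$$

For $n=2$ this is a theorem of Sarnak \cite{Sa}. Eskin, Margulis and Mozes \cite{EMM2} proved it under an explicit Diophantine condition, and Lindenstrauss, Mohammadi and Wang \cite{LMW} added a rate. Higher correlations become accessible when the number of variables grows with $n$, see VanderKam \cite{Va} and Blomer and Li \cite{BL}. For binary forms, Aistleitner, Blomer and Radziwi\l\l\ \cite[Theorem 1]{ABR} showed that $T_3$ has the expected limit after integration over a box of $\bm\alpha$. They also explain why their approach stops at $n=3$. The recent paper \cite{KMW} records their theorem as the best result on higher correlations of binary forms.

\subsection{Correlations up to order five}
Our main result raises the order from three to five.

\begin{theorem}\label{thm:main}
Let $2\le n\le5$, let $R$ be a compact box in the cone of positive definite forms, and let $J$ be a bounded interval. Then
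$$\lim_{N\to\infty}\int_RT_n(\bm\alpha;I_2,\dots,I_n;N)\dd\mu_{\rm hyp}(\bm\alpha)=|I_2|\cdots|I_n|\,\mu_{\rm hyp}(R),$$
uniformly for intervals $I_2,\dots,I_n\subseteq J$.
\end{theorem}

The substance is the case $n=5$, from which we deduce the others.

\subsection{Long gaps}
It is shown in \cite{ABR} that almost every torus has $\limsup(\Lambda_{i+1}-\Lambda_i)\ge2.006$. Five moments give more.

\begin{corollary}\label{cor:gaps}
For almost every $\bm\alpha$ we have $\limsup_{i\to\infty}(\Lambda_{i+1}-\Lambda_i)\ge3.11$.
\end{corollary}

\subsection{Outline of the proof of Theorem \ref{thm:main}}
Put $M=\sqrt N$. We must count five lattice points $x_i=(u_i,v_i)$ of size $M$ lying within $1/M$ of a common ellipse centred at the origin. We fix $u=(u_1,\dots,u_5)$. Modulo $u$, the vector $v=(v_1,\dots,v_5)$ must then lie within $1/M$ of the cone over a space curve. This region splits into about $M$ boxes of dimensions
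$$M\times M\times1\times M^{-1}\times M^{-1}.$$
These have volume one. So each box defines a unimodular lattice, and moving along the curve acts on it by a unipotent flow. Ratner's theorem then gives equidistribution. Such boxes are familiar from the study of rational points near manifolds, see Beresnevich and Yang \cite{BY}. The equidistribution argument follows the pattern of Dani and Margulis \cite{DM} and Shah \cite{Sh2}.

As in \cite{EMM1,EMM2}, the main difficulty lies with the rare boxes that contain many lattice points. Differences of points in such a box give solutions $(u,v')$ with $v'$ short modulo $u$. After reducing the basis $u,v'$, these become solutions of the original problem at a lower energy. On its own this comparison neither gains nor loses. We gain because the smaller solutions persist along a longer piece of the curve, which we exploit by a covering argument in the spirit of Kleinbock and Margulis \cite{KM}. Finally, tuples in which two points are close together are treated by the broad--narrow decomposition of Bourgain and Guth \cite{BG}.

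\subsection{Closing remarks}
We do not reach the full conjecture. For general $n$ the boxes above have volume $M^{5-n}$, so for $n\ge6$ one faces a shrinking target, and our argument gives no asymptotic formula. Nor do we prove almost sure convergence.

The box $R$ has to stay out of the cusp. On a part of the cusp of measure $\asymp N^{-2}$ the first $N$ eigenvalues all lie in $[0,1]$, and this part contributes $\gg N^{n-3}$ when $I_j=[-1,1]$.

\subsection{Notational conventions}
For $u,v\in\R^5$ we write $u\cdot v$ for the scalar product, while $uv$ and $u^2$ are taken coordinatewise. We put $\one=(1,\dots,1)$ and call the elements of $\{\pm1\}^5$ \emph{sign vectors}. The notation $u\sim U$ means $u\in\Z^5$ and $U\le|u|<2U$. Once $u$ is given, $v^\perp$ is the component of $v$ orthogonal to $u$. For a rational subspace $P$ we write $\det P$ for the covolume of $P\cap\Z^5$. The letter $C$ denotes large constants that may change from line to line.

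\section{Proof of Theorem \ref{thm:main}: Reduction to two counting problems}\label{sec:red}

Let $\cQ$ be the hyperbolic plane of positive definite binary forms of determinant one, with its invariant measure ${\rm d}Q$. The form $q_{\bm\alpha}$ is a multiple of some $Q\in\cQ$, and the $\Lambda_i$ are the numbers $\frac\pi2Q(x)$. Let $\mathcal G\subset(\R^2)^5$ be the open set of tuples $X=(x_1,\dots,x_5)$ of pairwise linearly independent vectors.

\begin{prop}\label{prop:sep}
Let $F$ be continuous with compact support in $\cQ\times\mathcal G\times\R^4$, and put
$$G_N(X)=\int_\cQ F\Big(Q,\frac XM,\big(Q(x_j)-Q(x_1)\big)_{2\le j\le5}\Big)\dd Q .$$
Then $\sum_{X\in(\Z^2)^5}G_N(X)=\int G_N(X)\dd X+o(N)$.
\end{prop}

\begin{prop}\label{prop:close}
Fix a compact set $\cQ_0\subset\cQ$ and $\lambda\ge1$. Let $Z_{N,\sigma}(Q)$ count the $X\in(\Z^2)^5$ with
$$x_i\ne\pm x_j\ \ (i\ne j),\qquad N/\lambda\le Q(x_1)\le\lambda N,\qquad|Q(x_j)-Q(x_1)|\le\lambda,$$
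such that two of the lines $\R x_i$ make an angle at most $\sigma$. Then
$$\lim_{\sigma\to0}\limsup_{N\to\infty}\frac1N\int_{\cQ_0}Z_{N,\sigma}(Q)\dd Q=0 .$$
\end{prop}

We first deduce Theorem \ref{thm:main}. Let $\E$ denote the average over $E\in[N,2N]$ and over $Q$ with a fixed continuous, compactly supported probability density. We claim that for $n\le5$ and compactly supported Riemann integrable $g$,
\begin{equation}\label{moments}
\E\sum_{i_1,\dots,i_n\text{ distinct}}g(\Lambda_{i_1}-E,\dots,\Lambda_{i_n}-E)\longrightarrow\int_{\R^n}g .
\end{equation}

Let $n=5$. Integrate over $E$, approximate from above and below by continuous functions, and insert a continuous cutoff that removes small angles. Proposition \ref{prop:close} controls the part removed, and Proposition \ref{prop:sep} replaces the remaining sum by an integral. In polar coordinates for $Q$ we have ${\rm d}x=\frac12\dd(Q(x))\dd\theta$. Allowing for the signs $\pm x_i$ and the factor $\pi/2$, we obtain \eqref{moments} as the cutoff is removed.

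Now let $Y$ be the number of $\Lambda_i-E$ in a fixed interval of length $\ell$. Weyl's law gives $\E Y\to\ell$, and the case $n=5$ gives $\limsup\E Y^5\le(\ell+4)^5$. Since $|x-1|^5\le x^5-5x+4$ for $x\ge0$, it follows that
$$\lim_{\ell\to\infty}\limsup_{N\to\infty}\E|Y/\ell-1|^5=0 .$$
Suppose that $n\le4$ and that \eqref{moments} holds for $n+1$. The sum $\Sigma$ in \eqref{moments} is bounded in $L^{5/4}$. If the interval lies far to the right, then $\E[\Sigma Y/\ell]\to\int g$. H\"older's inequality now gives \eqref{moments} for $n$.

Finally let $g$ be the indicator function of $\{0\le t_1\le1,\ t_j-t_1\in I_j\}$, and sum over dyadic ranges of $E$. We have $\Lambda_N=N+O(\sqrt N)$ uniformly on compact sets. This proves Theorem \ref{thm:main} with a continuous weight in place of the indicator function of $R$. The weight is removed by positivity, and uniformity in the intervals follows from monotonicity.

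\section{Proof of Theorem \ref{thm:main}: Curves and boxes}\label{sec:geom}

\subsection{The curves}
A tuple of points $x_i=(u_i,v_i)$ gives two vectors $u,v\in\R^5$. We call the plane $W=\langle u,v\rangle$ \emph{generic} if the tuple lies in $\mathcal G$. In that case a non-zero vector of $W$ has at most one zero coordinate, and $W^2:=\langle u^2,uv,v^2\rangle$ has dimension three. Put
$$d(W)=\dist(\one,W^2),\qquad\cM=\{W\text{ generic}:d(W)=0\}.$$
Thus $W\in\cM$ means that $q(x_1)=\dots=q(x_5)=1$ for some quadratic form $q$, which is then unique.

We note two facts about sign vectors. If $W\in\cM$ contains one, then $q$ is the square of a linear form. Two independent sign vectors never span a generic plane.

Fix a compact set $\cK\subset\cM$. In this section and the next, implied constants may depend on $\cK$, but all exponents are absolute. For $u\neq0$ put
$$\xi(u)=\dist(\one,\R u^2)\asymp\min_{e\in\{\pm1\}^5}\dist(e,\R u),\qquad\Delta(u)=\min_{i<j}\frac{\big||u_i|-|u_j|\big|}{|u|}.$$
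Let $\cC_u$ be the set of unit vectors $v\perp u$ with $\langle u,v\rangle\in\cM$. Let $\cC_u(\rho)$ be the part on which this plane is within $\rho$ of $\cK$.

\begin{lemma}\label{lem:curve}
There are an absolute integer $m\ge3$ and a number $\rho_0>0$ with the following properties. If $\xi(u)>0$, then $\cC_u(\rho_0)$ is covered by $O(1)$ smooth arcs $\gamma(r)$ of $\cC_u$, parametrized by length, and each of its points lies on one of them at distance $\gg1$ from the ends. Moreover:
\begin{itemize}
\item[(a)] every derivative of $\gamma$ is bounded, and $|\gamma\wedge\gamma'\wedge\gamma''|\gg1$;
\item[(b)] $\max_{0\le i\le m}|w\cdot\gamma^{(i)}|\gg\Delta(u)|w|$ for all $w\perp u$;
\item[(c)] if $v\perp u$ is a unit vector and $W=\langle u,v\rangle$ is within $\rho_0/2$ of $\cK$, then $d(W)/\xi(u)\asymp\dist(v,\cC_u)$ as soon as either side is sufficiently small.
\end{itemize}
\end{lemma}

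\begin{proof}
Consider triples $(u,v,\Pi)$, where $u,v$ are orthonormal, $W=\langle u,v\rangle$ lies in a small compact neighbourhood of $\cK$, and $\Pi$ is a plane with $\one,u^2\in\Pi\subset W^2$. These triples form a compact set, so it suffices to argue near one of them. Write $\Pi=\langle u^2,\tau\rangle$ with $\tau=2Auv+Bv^2$.

If $\xi(u)>0$, then $\Pi=\langle\one,u^2\rangle$. For every plane $W'\ni u$ we then have $d(W')=\xi(u)\dist(\tau_0,W'^2)$, where $\tau_0\in\Pi$ is a unit vector orthogonal to $u^2$. The condition $\tau\in W^2$ has the linearization
$$\dot v\mapsto2(Au+Bv)\dot v\pmod{W^2}.$$
This map is onto $\R^5/W^2$, because $Au+Bv$ has at most one zero coordinate and $\one\in W^2$. The implicit function theorem, with parameters $u$ and $\Pi$, gives the arcs, the upper bounds in (a), and (c). For the remaining claims we parametrize the curve explicitly.

Suppose first that $B=0$ at the given triple. Then no $u_i$ vanishes, since $\one\in\Pi$. Normalize $A=1$, and define $v(t)$ by $2uv(t)+tv(t)^2=\tau$. At $t=0$ the derivative $v^{(j)}$ is a non-zero multiple of $v^{j+1}/u^j$. The ratios $v_i/u_i$ are distinct, so $u,v,v',v'',v'''$ are independent. This persists at nearby triples, and gives (a) and (b).

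Suppose now that $B\ne0$. Put $\phi=Au+Bv$, so that $\Pi=\langle u^2,\phi^2\rangle$. Number the coordinates so that $u_1\ne0$ and $\phi_i\ne0$ for $i\ge2$. With $t_0=\phi_1/u_1$, the curve is given by the planes $\langle u,\phi(t)\rangle$, where
$$\phi_1(t)=tu_1,\qquad\phi_i(t)^2=L_i(t^2):=\phi_i^2+(t^2-t_0^2)u_i^2,\qquad\phi(t_0)=\phi .$$
If $t_0\ne0$, then $u,\phi,\phi',\phi''$ span the same space as $u,\phi,u^2/\phi,u^4/\phi^3$. These are independent, since a non-zero binary quartic cannot vanish at five distinct points of the projective line. If $t_0=0$, then $\phi'=(u_1,0,0,0,0)$, and $u,\phi,u^2/\phi$ are independent on the last four coordinates. This proves (a).

Since $W$ is generic, no three of the affine functions $L_i$ are proportional. Suppose that $L_i$ and $L_j$ are proportional at the given triple. Then they are non-constant and do not vanish at $t_0^2$. At nearby triples write $L_j=c^2(L_i+\theta)$. As $\one$ is a bounded combination of $u^2$ and $\phi^2$, we have
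$$|\theta|\asymp|\phi_i^2u_j^2-\phi_j^2u_i^2|\gg|u_i^2-u_j^2|\gg\Delta(u).$$
For each such pair replace $\phi_j(t)$ by $(\sqrt{L_i+\theta}-\sqrt{L_i})/\theta$. This is analytic at $\theta=0$, with value $1/(2\sqrt{L_i})$.

Square roots of pairwise non-proportional affine functions of $x$ are linearly independent over $\mathbb C(x)$. Hence the five resulting functions are linearly independent at the given triple. A non-trivial combination of them vanishes to order at most an absolute constant $m$. Indeed, clearing denominators and multiplying over all choices of signs gives a non-zero polynomial of bounded degree. So their $m$-jets are uniformly independent nearby. Undoing the replacement costs a factor $\min|\theta|\gg\Delta(u)$, and (b) follows.
\end{proof}

\subsection{The boxes}
Let $\gamma,\gamma',e_3,e_4$ be the Frenet frame in $u^\perp$, so that $\gamma''=-\gamma+ke_3$ with $k\asymp1$. Given $V>0$ and $0<\delta\le1$, we introduce coordinates on $\R^5$ by
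\begin{equation}\label{coords}
v=su+V\big(z_1\gamma+\delta^{1/2}z_2\gamma'+\delta z_3e_3+\delta z_4e_4\big).
\end{equation}
For fixed $v$, and in terms of the \emph{time} $t=r/\sqrt\delta$, we have
\begin{equation}\label{frenet}
\dot z_1=\delta z_2,\quad\dot z_2=-z_1+k\delta z_3,\quad\dot z_3=-kz_2+O(\sqrt\delta|z_4|),\quad\dot z_4=O(\sqrt\delta|z_3|).
\end{equation}
Put
$$\mathcal B(a,b)=\{|s|,|z_3|,|z_4|\le1,\ |z_1|\le a,\ |z_2|\le b\},\qquad h=\#(\Z^5\cap\mathcal B(1,1)).$$
By \eqref{frenet}, the box $\mathcal B(1,1)$ changes by a bounded distortion in unit time. For $u\sim U$ its volume is of order
$$\nu=UV^4\delta^{5/2}.$$

Let $\|\cdot\|$ be the Euclidean norm of the coordinates $(s,z_1,\dots,z_4)$, extended to exterior powers. By Minkowski's second theorem,
\begin{equation}\label{mink}
\|p\|\gg1/h\qquad\text{for all }0\ne p\in\textstyle\bigwedge^j\Z^5,
\end{equation}
and $\|p\|\asymp1/h$ if $p$ is the primitive Pl\"ucker vector of the span of $\Z^5\cap\mathcal B(1,1)$. This span contains $u$. By \eqref{mink} and packing, there are $O(1+(xh)^{10})$ integral $p$ with $\|p\|\le x$. The same statements hold for $\mathcal B(a,b)$ with the corresponding norm.

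For $u\sim U$ put
$$\kappa(u)=\max_{0\le j\le4}\ \max_{\substack{P\ni u\text{ rational}\\\dim P=j+1}}\frac{U^{1-j/4}}{\det P}\ge1 .$$
There are $O(Y^5)$ rational subspaces with $\det P\le Y$, by Schmidt \cite{Sc}. If $\det P\le U$, then $P$ contains $O(U^{j+1}/\det P)$ vectors $u\sim U$. Summing dyadically gives the first of the following bounds for the number of $u\sim U$:
\begin{equation}\label{rare}
\begin{aligned}
\#\{\kappa\ge x\}&\ll x^{-4}U^5,&\#\{0<\xi\le x\}&\ll x^4U^5,\\
\#\{0<\Delta\le x\}&\ll xU^5,&\qquad\#\{\Delta=0,\ 0<\xi\le x\}&\ll x^3U^4 .
\end{aligned}
\end{equation}
The others hold because non-zero values of $\xi$ and $\Delta$ are $\gg1/U$.

Let $P\ni u$ be rational of dimension $j+1$, with primitive Pl\"ucker vector $p$. Let $\hat p$ be a unit Pl\"ucker vector of $P\cap u^\perp$. Then
\begin{equation}\label{plucker}
\|p\|^{-1}\asymp\frac{UV^j}{|\hat p|_\delta\det P}\ll\frac{\kappa(u)\,\nu^{j/4}\delta^{-5j/8}}{|\hat p|_\delta},
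\end{equation}
where $|\cdot|_\delta$ gives the frame vectors the lengths $1,\delta^{-1/2},\delta^{-1},\delta^{-1}$. For $j=0,\dots,4$ we have respectively $|\hat p|_\delta\ge1,1,\delta^{-1/2},\delta^{-3/2},\delta^{-5/2}$. This gives the trivial bound
\begin{equation}\label{trivial}
h\ll\delta^{-3/4}\kappa(u)(1+\nu).
\end{equation}

The next lemma says that no single subspace can make $h$ large along a whole arc. Put $\beta=1/(400m)$ and
$$\Theta(u)=\kappa(u)(1+\nu)+\begin{cases}\kappa(u)\nu^{3/4}\Delta(u)^{-0.38},&\Delta(u)>0,\\UV^3\delta^{3/2},&\Delta(u)=0.\end{cases}$$

\begin{lemma}\label{lem:expand}
Let $\delta$ be small and let $I$ be an arc of length $\delta^{2\beta}$. On $I$, the function $\|p\|^2$ is comparable to a polynomial in $r$ of degree at most an absolute constant $D$. Moreover $\sup_I\|p\|\gg1/\Theta(u)$.
\end{lemma}

\begin{proof}
Replace the frame by its Taylor polynomial of degree $\lceil2/\beta\rceil$. The error is $O(\delta^4)$, which proves the first claim. The same approximation shows the following. If a function with bounded derivatives has, at some point of $I$, a derivative of order at most $m$ of size $x\gg\delta$, then its supremum on $I$ is $\gg x\delta^{1/200}$.

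Let $\hat p\in\bigwedge^ju^\perp$ be any unit vector. For $j=1$ consider $\hat p\wedge\gamma\wedge\gamma'$. If this function and its first derivative are small, then $\hat p$ is close to $\pm\gamma$, and the second derivative is $\gg1$. For $j=2$, the function $\hat p\wedge\gamma$ and its first two derivatives cannot all be small. Both statements follow from Lemma \ref{lem:curve}(a). For $j=3$ we apply Lemma \ref{lem:curve}(b) to $\hat p\wedge\gamma$. Hence
\begin{equation}\label{expand}
\sup_I|\hat p|_\delta\gg\delta^{1/200}\cdot\begin{cases}\delta^{-1},&j=1,\\\delta^{-3/2},&j=2,\\\Delta(u)\delta^{-5/2},&j=3,\ \Delta(u)\ge\delta.\end{cases}
\end{equation}
Insert this into \eqref{plucker}, using $\Delta^{-1}\le\Delta^{-0.38}\delta^{-0.62}$ in the last case. In all other cases use the trivial lower bound for $|\hat p|_\delta$, together with $\det P\ge1$ when $j=3$ and $\Delta=0$.
\end{proof}

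\subsection{A covering lemma}
The following lemma will be used twice.

\begin{lemma}\label{lem:cover}
Let $T,K\ge1$. Let $(f_p)$ be a countable family of non-negative polynomials of degree at most $D$ on an interval $I$, each with $\sup_If_p>(4T)^D$. Put $Z(r)=\#\{p:f_p(r)\le(4T)^D\}$. Then
$$\Big|\bigcup_p\{f_p\le1\}\Big|\ll_D|\{Z>K\}|+\frac KT|\{Z\ge1\}|,$$
all sets being taken inside $I$.
\end{lemma}

\begin{proof}
Let $J$ be one of the $O(1)$ components of $\{f_p\le1\}$. By Chebyshev's bound for the growth of polynomials, $f_p\le(4T)^D$ on every interval containing $J$ of length at most $T|J|$. So $T|J|<|I|$, and we can choose $J\subset J'\subset I$ with $|J'|=T|J|$.

By Vitali's lemma, the intervals $J'$ on half of which $Z>K$ have a union of measure $\ll|\{Z>K\}|$. The others satisfy $|J|\le\frac2T|J'\cap\{Z\le K\}|$, and each point lies in $O(K)$ of the sets $J'\cap\{Z\le K\}$.
\end{proof}

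\section{Proof of Theorem \ref{thm:main}: Diophantine analysis}\label{sec:dioph}

Let $0<\eps\le\eps_0$, where $\eps_0$ is small in terms of $\cK$. For a vector $u$ with $\xi(u)>0$ we use the boxes with
$$\delta=\delta_u=\min(1,\eps/\xi(u)).$$
Define
$$S(U,V,\eps)=\sum_{u\sim U,\ \xi(u)>0}\delta_u^{-1/2}\int_{\cC_u(\eps^\beta)}h\dd r,\qquad\cN(U,V,\eps)=U^5\eps^{-1/2}+U^6V^4\eps^2 .$$
We call $(U,V,\eps)$ \emph{admissible} if $U\ge1$ and $UV\eps\ge1$. The \emph{sign directions} of $u$ are the unit vectors $e^\perp/|e^\perp|$, where $e$ is a sign vector.

\begin{prop}\label{prop:tail}
For admissible triples we have $S\ll\cN$. Moreover, there is an absolute $c>0$ with the following property. Let $\eta\ge\eps^{1/100}$ be sufficiently small. For each $u\sim U$ with $\xi(u)\ge\eps^{1/2}$, let $\Omega_u\subset\cC_u(\eps^\beta)$ be a measurable set at distance at least $\eta^{-9}\delta_u^{1/2}$ from all sign directions. Then
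\begin{equation}\label{tail}
\sum_u\delta_u^{-1/2}\int_{\Omega_u}h\dd r\ll\eta^{-4}\sum_u\delta_u^{-1/2}\Theta(u)|\Omega_u|+\eta^c\cN .
\end{equation}
\end{prop}

The proof occupies the rest of this section.

\subsection{Preliminary bounds}
For admissible triples we have
\begin{equation}\label{Thetasum}
\sum_{u\sim U,\ \xi(u)>0}\xi(u)^{-1/100}\delta_u^{-1/2}\Theta(u)\ll\cN .
\end{equation}
To see this, put $\nu_0=UV^4\eps^{5/2}$, so that $\cN=U^5\eps^{-1/2}(1+\nu_0)$. Then
$$\delta_u^{-1/2}(1+\nu)\ll\eps^{-1/2}(1+\nu_0)\xi^{-2},\qquad\delta_u^{-1/2}\nu^{3/4}\le\eps^{-1/2}\nu_0^{3/4}\xi^{-11/8}.$$
By \eqref{rare} and H\"older's inequality, $\kappa\xi^{-2.01}$ has bounded average, and so does $\kappa\xi^{-1.385}\Delta^{-0.38}$ on $\{\Delta>0\}$. For the latter, note that $\frac14+\frac{1.385}4+0.38<1$. The extra term for $\Delta=0$ contributes
$$\ll UV^3\eps\sum_{\Delta=0}\xi^{-1.01}\ll U^5V^3\eps\le\cN .$$

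Next, \eqref{rare} gives $\sum_{0<\xi\le x}\kappa\xi^{-2}\ll xU^5$. So the trivial bound \eqref{trivial} suffices for small $\xi$:
\begin{equation}\label{smallxi}
\sum_{u\sim U,\ 0<\xi(u)<\eps^{1/2}}\delta_u^{-1/2}\cdot\delta_u^{-3/4}\kappa(u)(1+\nu)\ll\eps^{1/8}\cN .
\end{equation}

Let $H(\eps)$ be $1$ plus the supremum of $S/\cN$ over all admissible $(U,V,\eps')$ with $\eps\le\eps'\le\eps_0$. By \eqref{trivial} and \eqref{Thetasum} we have $H(\eps)\ll\eps^{-3/4}$. We must show that $H$ is bounded.

\subsection{Changing the basis}
The condition $d(W)\le\eps$ does not depend on the basis of $W$. This allows us to dispense with the first term of $\cN$.

\begin{lemma}\label{lem:pairs}
Let $Y\eps\ge1$. Consider the rank two lattices in $\Z^5$ of covolume $\asymp Y$ whose plane $W$ is within $\eps^\beta/2$ of $\cK$, satisfies $d(W)\le\eps$, and contains no sign vector. Their number is $O(H(\eps)Y^5\eps^2)$. For any $U\ge1$, the total number of their bases $u,v$ with $u\sim U$ and $|u\cdot v|\le|u|^2$ is $O(H(\eps)U^2Y^4\eps^2)$.
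\end{lemma}

\begin{proof}
We begin with the second claim for $U\ll\sqrt Y$. Put $V=CY/U$, and note that $\xi(u)>0$. If $\delta_u$ is small, Lemma \ref{lem:curve}(c) shows that $v\in\mathcal B(1,1)$ along an arc of length $\delta_u^{1/2}$. If $\xi(u)\ge\eps^{1/2}$, this arc lies in $\cC_u(\eps^\beta)$, so there are at most $S(U,V,\eps)$ such pairs.

The remaining pairs are bounded by \eqref{smallxi}. This includes the case $\delta_u\gg1$, since the whole cylinder $|s|\le1$, $|v^\perp|\le V$ contains $O(\kappa(u)(1+UV^4))$ lattice points. Finally $\cN(U,V,\eps)\ll U^2Y^4\eps^2$, because $U\ll\sqrt Y$ and $Y\eps\ge1$.

Every lattice has a reduced basis, so summing over dyadic $U\ll\sqrt Y$ gives the first claim. For $U\ge\sqrt Y$, each lattice has $O(U^2/Y)$ primitive vectors $u\sim U$, and each of them has $O(1)$ completions $v$.
\end{proof}

\subsection{Counting in a smaller box}
From now on $(U,V,\eps)$ is admissible, $\xi(u)\ge\eps^{1/2}$, and $\eta\ge\eps^{1/100}$ is sufficiently small. In particular $\delta_u\le\eps^{1/2}\le\eta^{50}$. Implied constants do not depend on $\eta$. Put $b=\eta^2$, and let $h^*$ be the number of points of $\Z^5\setminus\R u$ in $\mathcal B(\eta,b)$.

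\begin{lemma}\label{lem:small}
For measurable sets $\Omega_u'\subset\cC_u(C\eps^\beta)$ we have
$$\sum_u\delta_u^{-1/2}\int_{\Omega_u'}h^*\dd r\ll\eta^3H(\eps)\cN+\eta^{-5}\cN .$$
The last term can be omitted if each $\Omega_u'$ is at distance $\gg\eta^{-9}\delta_u^{1/2}$ from the sign directions.
\end{lemma}

\begin{proof}
The left side is the sum, over pairs $(u,v)$, of the time that $v$ spends in $\mathcal B(\eta,b)$. We split the box into three parts. The curves and the conditions are semialgebraic of bounded complexity, so $v$ visits each region below in $O(1)$ intervals of time.

We shall pass to parameters $\eps'$ with $\eps/\eta\le\eps'\ll\eta^{-16}\eps$. All planes that occur are within $O(\eps^\beta)$ of $\cK$, hence within $\eps'^\beta/2$. Also $H(\eps')\le H(\eps)$.

\emph{Case 1: $|z_1|\asymp a$, where $a$ is dyadic and $b^5\le a\le\eta$.} By the second equation in \eqref{frenet}, the time spent is $O(b/a)$. It is also $O(a^{-1/2})$, as one sees from the second equation when $|z_2|\le\sqrt a$ and from the third otherwise.

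Put $J=\max(a^{-1/2},b/a)$. The direction of $\pm v^\perp$ is within $O(J^2\delta_u)$ of $\gamma(r+\delta_u^{1/2}z_2/z_1)$. By Lemma \ref{lem:curve}(c), the plane $W=\langle u,v\rangle$ has $d(W)\le\eps':=CJ^2\eps$. The covolume of $\Z u+\Z v$ is of order $Y=aUV$, and $Y\eps'\ge1$. By Lemma \ref{lem:pairs}, there are $O(H(\eps)a^4J^4\cN)$ pairs for which $W$ contains no sign vector. They contribute
$$\ll H(\eps)\cN\Big(\sum_{b^2\le a\le\eta}a^2\cdot\frac ba+\sum_{b^5\le a\le b^2}b^4a^{-1/2}\Big)\ll\eta^3H(\eps)\cN .$$

Suppose instead that $W$ contains a sign vector $e$. Then $W=\langle u,e\rangle$ and $\det W\ll U$. There are $O(y^4)$ such planes with $\det W\asymp y$, and each contains $O(U^2/y\cdot UV/y)$ of our pairs. The number of pairs is therefore
$$\ll U^5V\le U^5(\eps^{-1/2}+V^3\eps)\le\cN .$$
Each spends a time $O(b^{-5/2})=O(\eta^{-5})$. During that time $\gamma$ is within $O(\eta^{-8}\delta_u^{1/2})$ of a sign direction, which explains the last assertion of the lemma.

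\emph{Case 2: $|z_1|\le b^5$ and $b^2\le|z_2|\le b$.} The time spent is $O(b^{-2})$. For a time $b^{-4}$, the vector $v$ lies in the box $\mathcal B(1,1)$ with parameters $Cb^5V$ and $b^{-8}\delta_u$. So the number of pairs is at most
$$S(U,Cb^5V,b^{-8}\eps)\ll b^4H(\eps)\cN .$$
The contribution is $O(b^2H(\eps)\cN)$.

\emph{Case 3: $|z_1|\le b^5$ and $|z_2|\le b^2$.} Here $v\in\mathcal B(b^4,b^2)$, which is the box $\mathcal B(1,1)$ with parameters $b^4V$ and $b^{-4}\delta_u$. If this box contains a lattice point outside $\R u$, then multiplying $V$ by $b^{-3/2}$ multiplies the number of its lattice points by $\gg b^{-3/2}$. This follows from \eqref{mink}. So the contribution is
$$\ll b^{3/2}\cdot b^{-2}S(U,b^{5/2}V,b^{-4}\eps)\ll b^{3/2}H(\eps)\cN .$$
The triples used in the last two cases are admissible, and $b^{3/2}=\eta^3$.
\end{proof}

\subsection{The gain}
The pigeonhole principle gives $h\ll\eta^{-3}h^*$ when $h$ is large. This would exactly cancel the factor $\eta^3$ in Lemma \ref{lem:small}. On average we can do better.

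\begin{lemma}\label{lem:gain}
There is an absolute $c>0$ such that, on every arc $I$ of length $\delta_u^{2\beta}$,
$$\int_{I\cap\{h\ge\eta^{-4}\Theta(u)\}}h\dd r\ll\eta^{c-3}\int_Ih^*\dd r .$$
\end{lemma}

\begin{proof}
Let $h_\eta=\#(\Z^5\cap\mathcal B(\eta,\eta^2))$, and let $\|\cdot\|_\eta$ be the norm belonging to this box. Fix $n\ge\eta^{-4}\Theta(u)$. For each primitive Pl\"ucker vector $p$ of a rational subspace containing $u$, Lemma \ref{lem:expand} gives a polynomial $f_p\asymp n^2\|p\|^2$. We normalize these so that $\{h\ge n\}\subset\bigcup_p\{f_p\le1\}$, and keep only those $p$ with $\inf_If_p\le1$.

Put $T=\eta^{-2/D}$ and $K=T^{1/2}$. Lemma \ref{lem:expand} gives $\sup_If_p\gg\eta^{-8}$, so Lemma \ref{lem:cover} applies.

Suppose that $f_p(r)\le(4T)^D$, so that $\|p\|\ll1/(\eta n)$ at $r$. In passing to $\|\cdot\|_\eta$, the components of $p$ that involve $\gamma\wedge\gamma'$ are multiplied by $\eta^{-3}$. All others are multiplied by at most $\eta^{-2}$. The former components carry the smallest weight in $|\cdot|_\delta$. At every $r$ they are therefore bounded by $\inf_I\|p\|\ll1/n$. We conclude that
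$$\|p\|_\eta\ll\frac1{\eta^3n}\qquad\text{at }r .$$

By \eqref{mink} and the packing bound, $Z\ge1$ now implies $h_\eta\gg\eta^3n$, and $Z>K$ implies $h_\eta\gg K^{1/10}\eta^3n$. The box contains only $O(\kappa(u))$ lattice points of $\R u$, so the same bounds hold for $h^*$. Hence
$$|\{h\ge n\}|\ll|\{h^*\ge K^{1/10}\eta^3n/C\}|+K^{-1}|\{h^*\ge\eta^3n/C\}| .$$
Multiply by $n$ and sum over dyadic $n$. This gives the lemma with $c=1/(10D)$.
\end{proof}

\subsection{Closing the induction}
Cover $\cC_u(\eps^\beta)$ with bounded overlap by arcs of length $\delta_u^{2\beta}\le\eps^\beta$. By \eqref{Thetasum}, \eqref{smallxi} and Lemmas \ref{lem:small} and \ref{lem:gain},
$$S(U,V,\eps)\ll\big(\eta^{-8}+\eta^cH(\eps)\big)\cN\qquad(\eps\le\eta^{100}).$$
Fix $\eta$ small enough, and use the trivial bound for $\eps>\eta^{100}$. Since $H$ is monotone, we obtain $H(\eps)\le C+\frac12H(\eps)$. Thus $H\ll1$.

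It remains to prove \eqref{tail}. Two independent sign vectors do not span a generic plane, so a point of $\Omega_u$ is close to at most one sign direction. Starting from this point, follow the curve for a length $\delta_u^{2\beta}$, moving away from that direction if there is one. The resulting arc stays at distance $\gg\eta^{-9}\delta_u^{1/2}$ from all sign directions. Cover $\Omega_u$ by such arcs with bounded overlap. Then \eqref{tail} follows from Lemma \ref{lem:gain} and the second form of Lemma \ref{lem:small}. \qed

\section{Proof of Theorem \ref{thm:main}: Equidistribution}\label{sec:equi}

In this section we prove Proposition \ref{prop:sep}.

\subsection{Passing to lattices}
By a partition of unity, we may assume that $F$ is supported close to a point $(Q,X)\in\cQ\times\mathcal G$ with $Q(x_1)=\dots=Q(x_5)$. Away from such points $G_N$ vanishes for large $N$. Up to scaling, only finitely many linear forms $\ell$ satisfy $|\ell(x_i)|=|\ell(x_j)|$ for some $i\ne j$, or are proportional to some $Q(x_i,\cdot)$. After a change of variables in ${\rm SL}_2(\Z)$ we may therefore assume that on the support
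$$\Delta(u)\gg1,\qquad\frac{\partial Q}{\partial v}(x_i)\ne0\quad(1\le i\le5).$$

Put $\bar u=u/M$. Locally, the vectors $p$ with $\langle\bar u,p\rangle\in\cM$ form a three-dimensional manifold $\{s\bar u+a\gamma(r)\}$. Here $r$ runs over a short interval $I$, and $\gamma$ depends smoothly on $\bar u$. Each such $p$ determines smoothly the form $Q_p\in\cQ$ that takes equal values at the points $(\bar u_i,p_i)$.

Write $v/M=p+w/N$, with $p$ on the manifold and $w$ normal to it, and write $Q=Q_p+\zeta/N$ in local coordinates. Since $\partial Q/\partial v\ne0$, the integrand of $G_N$ vanishes unless $w,\zeta\ll1$. Up to $o(1)$, the four differences $Q(x_j)-Q(x_1)$ are given by an invertible linear function of $(w,\zeta)$. Hence, uniformly,
$$N^2G_N(u,v)=\Psi(\bar u,p,w)+o(1),$$
where $\Psi$ is continuous with compact support.

Use the coordinates \eqref{coords} with $V=M$ and $\delta=1/N$. For bounded $z_2$, on the support of $G_N$,
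$$p=s\bar u+z_1\gamma+o(1),\qquad w=\Big(z_3-\frac{kz_2^2}{2z_1}\Big)e_3+z_4e_4+o(1).$$
Let $\chi\ge0$ be continuous and compactly supported, with integral one. By \eqref{frenet}, we have $M\int_I|z_1|\chi(z_2)\dd r=1+o(1)$ on the support of $G_N$.

Let $\Gamma(u,r)$ be the image of $\Z^5$ in the coordinates
$$y=(y_0,\dots,y_4)=(s,\ z_1,\ z_2,\ z_3/k,\ k|\bar u|z_4).$$
This is a unimodular lattice. We have shown that
\begin{equation}\label{siegel}
\frac1N\sum_{u,v}G_N(u,v)=\frac1{M^5}\sum_u\int_I\Big(\sum_{y\in\Gamma(u,r)}f_{\bar u,r}(y)+o(h)\Big)\dd r .
\end{equation}
Here $f$ is continuous and compactly supported in all its variables, and vanishes near $y_1=0$.

Apply Proposition \ref{prop:tail} with $U,V\asymp M$ and $\eps=1/N$, and with $\cK$ containing all our planes. We have $\xi(u)\gg1$ and $\Theta(u)\ll\kappa(u)$. The sign directions are at distance $\gg1$, because our forms are definite. So for each fixed small $\eta$, all large $N$ and all sets $\Omega_u\subset I$,
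$$M^{-5}\sum_u\int_{\Omega_u}h\dd r\ll\eta^{-4}M^{-5}\sum_u\kappa(u)|\Omega_u|+\eta^c .$$
By \eqref{rare}, it follows that $h$ is \emph{uniformly integrable} as a function of $(u,r)$.

Let $b_0,\dots,b_4$ be the standard basis in the coordinates $y$. If $u$ has greatest common divisor $g$, then $\Gamma(u,r)$ lies in the space $\mathcal X_g$ of unimodular lattices having $b_0/g$ as a primitive vector. This is a homogeneous space of finite volume for the stabilizer $\mathbf G\cong{\rm SL}_4\ltimes\R^4$ of $b_0$.

\begin{lemma}\label{lem:equi}
Fix $g$, a small cube in the range of $\bar u$, and a subinterval of $I$. Choose $u$ uniformly among the vectors with greatest common divisor $g$ and with $\bar u$ in the cube, and choose $r$ uniformly in the subinterval. Then the law $\mu_N$ of $\Gamma(u,r)$ converges to the invariant probability measure on $\mathcal X_g$.
\end{lemma}

Assume this for the moment. By Siegel's mean value formula for ${\rm SL}_4$, after averaging over the torus fibre, $\sum_{y\in\Gamma\setminus\R b_0}f(y)$ has mean $\int f$ on $\mathcal X_g$. Large values of $g$ are rare. So by uniform integrability we may replace the sum over $y$ in \eqref{siegel} by an integral, with a total error $o(1)$.

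Retracing our steps, we arrive at $N^{-1}\sum_u\int G_N(u,v)\dd v$. The substitution $v_j\mapsto Q(x_j)$ shows that $M^3\int G_N(M\bar u,v)\dd v$ converges uniformly to a continuous function of $\bar u$. Hence the sum over $u$ is a Riemann sum, and Proposition \ref{prop:sep} follows.

\subsection{Proof of Lemma \ref{lem:equi}}
The mean of $h$ is bounded, so the measures $\mu_N$ are tight by Mahler's criterion. Let $\mu$ be a limit point. By \eqref{frenet}, it is invariant under the unipotent group $A=\{A_t\}$ whose generator acts by
$$b_1\mapsto-b_2,\qquad b_2\mapsto-b_3,\qquad b_0,b_3,b_4\mapsto0 .$$

We use Ratner's equidistribution theorem \cite{Ra}, together with \cite[Proposition 3.2]{Sh1}, in the following form. \emph{Give $\mathbf G$ the rational structure defined by $\Gamma\in\mathcal X_g$. If no proper algebraic $\Q$-subgroup of $\mathbf G$ contains $A$, then the orbit $A_t\Gamma$ is equidistributed in $\mathcal X_g$.} It suffices to verify this hypothesis for $\mu$-almost all $\Gamma$.

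Write $\R^4=\R^5/\R b_0$. Let $\mathcal E$ be one of the following spaces: $\bigwedge^j\R^4$ with $1\le j\le3$, the quadratic forms on $\R^4$, or the linear forms on $\R^5$. Each $\Gamma\in\mathcal X_g$ induces a lattice $\Gamma_{\mathcal E}$ in $\mathcal E$.

\medskip
\noindent\textbf{Claim.} \emph{Let $\mathcal Y\subset\mathcal E$ be a subspace. If $\Gamma_{\mathcal E}\cap\mathcal Y$ has rank at most one for $\mu$-almost all $\Gamma$, then it is zero for $\mu$-almost all $\Gamma$.}
\medskip

By \eqref{rare}, at the cost of an arbitrarily small probability we may assume that $\kappa(u)$ is bounded. Then the projection of $M^{1/4}\Z^5$ to $u^\perp$ stays in a compact set of lattices. Relative to this lattice, the coordinates $y_1,\dots,y_4$ carry factors of order $M^{-5/4},M^{-1/4},M^{3/4},M^{3/4}$.

Follow a non-zero vector $p(r)\in\Gamma(u,r)_{\mathcal E}$ along an arc of length $\delta^{2\beta}$. We assert that $\sup|p(r)|\gg M^{1/4}$. For exterior powers this follows from \eqref{expand}. For a quadratic form $q$ on the rescaled lattice, the coefficients of the monomials $y_1y_i$ have total size $\gg M^{1/2}|q(\gamma,\cdot)|$, and we apply Lemma \ref{lem:curve}(b) to a row of $q$. A linear form $w\in\Z^5$ has the coefficients $w\cdot u$ and $Mw\cdot\gamma$, and we apply Lemma \ref{lem:curve}(b) to $w^\perp$.

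Fix $B,T\ge1$ and $\theta>0$. As in Lemma \ref{lem:expand}, the function
$$B^{-2}|p(r)|^2+\theta^{-2}\dist(p(r),\mathcal Y)^2$$
is comparable on each arc to a polynomial of absolutely bounded degree. Apply Lemma \ref{lem:cover} with $K=1$ to the primitive vectors $p$ modulo sign. Average over the arcs and over $u$, and let $N\to\infty$. We obtain
$$\mu\{\Gamma:\ \Gamma_{\mathcal E}\cap\mathcal Y\text{ contains some }p\text{ with }0<|p|<B\}\ll\mu(\mathcal Z_\theta)+1/T .$$
Here $\mathcal Z_\theta$ is the closed set of $\Gamma$ for which $\Gamma_{\mathcal E}$ has two independent vectors of length at most $C_TB$ within $C_T\theta$ of $\mathcal Y$. As $\theta\to0$, these sets decrease to a null set by hypothesis. Letting $T\to\infty$ and then $B\to\infty$ proves the claim.

\medskip
We now apply the claim four times. Rationality always refers to $\Gamma$.

(1) The hypothesis is trivial when $\mathcal Y$ is a line. So any given non-zero proper subspace of $\R^4$ is almost surely irrational.

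(2) The $A$-fixed vectors in $\bigwedge^j\R^4$, for $j=1,2,3$, form the planes
$$\langle b_3,b_4\rangle,\qquad\langle b_2\wedge b_3,\ b_3\wedge b_4\rangle,\qquad\langle b_1\wedge b_2\wedge b_3,\ b_2\wedge b_3\wedge b_4\rangle .$$
Two independent lattice vectors in one of them would make $\langle b_3,b_4\rangle$, $\langle b_3\rangle$ or $\langle b_2,b_3\rangle$ rational, respectively. This is excluded by (1). So almost surely $\R^4$ has no non-zero proper rational $A$-invariant subspace.

(3) Let $\mathbf L$ be the smallest $\Q$-subgroup of ${\rm SL}_4$ containing the image of $A$. By (2) it acts irreducibly over $\Q$, so it is reductive. By minimality it is connected and semisimple. Its irreducible constituents over $\mathbb C$ all have the same dimension. Since $A$ has Jordan blocks of sizes $3$ and $1$, the action is absolutely irreducible.

The complexified Lie algebra is therefore $\mathfrak{sl}_2$, $\mathfrak{sp}_4$, $\mathfrak{so}_4$ or $\mathfrak{sl}_4$. The first two preserve a symplectic form, which is incompatible with a single Jordan block of size $3$. In the third case there is an invariant quadratic form, unique up to scaling and hence rational. Every rational $A$-invariant form is $\mathbf L$-invariant. So the claim applies to the space of $A$-invariant quadratic forms, and it excludes $\mathfrak{so}_4$. Thus $\mathbf L={\rm SL}_4$ almost surely.

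(4) Two independent rational $A$-invariant linear forms on $\R^5$ would have a non-zero rational combination vanishing at $b_0$, contrary to (2). By the claim, almost surely there is no non-zero form of this kind.

Let $\mathbf L'$ be the smallest $\Q$-subgroup of $\mathbf G$ containing $A$. By (3) it maps onto ${\rm SL}_4$, so it either contains the unipotent radical of $\mathbf G$ or meets it trivially. In the second case $\mathbf L'$ is semisimple and preserves a rational complement to $\R b_0$, contrary to (4). Hence $\mathbf L'=\mathbf G$. \qed

\section{Conclusion of the proof of Theorem \ref{thm:main}: Short arcs}\label{sec:arcs}

It remains to prove Proposition \ref{prop:close}. In this section $\E$ is the average over $Q\in\cQ_0$ and $E\asymp N$. We consider the points $\pm x\in\Z^2$ with $Q(x)=E+O(1)$, and measure their angles in $\R/\pi\Z$ with respect to $Q$.

Let $K$ be a large integer. At level $j$, divide $\R/\pi\Z$ into $K^j$ equal arcs $\tau$, starting from any fixed origin, and put $\sigma=K^{-j}$. Let $f_\tau$ be the number of our points with angle in $\tau$. Call five points in $\tau$ \emph{broad} if they lie in distinct, pairwise non-adjacent arcs of the next level. Let $b_\tau$ be the number of broad tuples. We shall prove that
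\begin{equation}\label{broad}
\sum_\tau\E f_\tau(f_\tau-1)\ll\sigma,\qquad\qquad\sum_\tau\E b_\tau\ll_K\sigma^{c_1}\quad(\sigma\ge N^{-1/3}),
\end{equation}
where $0<c_1<1$ does not depend on $K$.

For upper bounds we may let $Q$ range over forms of determinant between $1$ and $2$, with Lebesgue measure on the coefficients. We may also unfold the action of ${\rm GL}_2(\Z)$. Tuples modulo ${\rm GL}_2(\Z)$ correspond to the lattices $\Z u+\Z v$. Write $s(d)$ for the sum of the divisors of $d$.

\subsection{Pairs}
For large $N$, two of our points in $\tau$ have determinant $\pm d$ with $1\le d\ll\sigma N$. There are $s(d)$ classes for each $d$. The map from $Q$ to the Gram matrix of the pair has Jacobian $d^3$. The diagonal entries are confined to intervals of length $O(1)$, and the off-diagonal entry to a set of measure $O(d^2/N)$. The total is $\ll\sum_ds(d)/(dN)\ll\sigma$, as required.

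\subsection{Very short arcs}
We use Jarn\'ik's argument \cite{Ja}. Three of our points in an arc of length $\sigma$ span a triangle of area $O(\sigma^3N+\sigma)$. So they are collinear if $\sigma$ is a small multiple of $N^{-1/3}$. Since $Q\gg1$ on non-zero lattice vectors, a line contains $O(1)$ of our points, and among any three of them two are at distance $O(1)$. Hence
\begin{equation}\label{jarnik}
f_\tau\ll1+\sigma N^{1/3}.
\end{equation}

Let $\sigma\ge N^{-1/3}$, and take three points of a broad tuple. Their determinants satisfy $|d_{ij}|\asymp\sigma N$. The map $Q\mapsto(Q(x_1),Q(x_2),Q(x_3))$ has Jacobian $\asymp|d_{12}d_{13}d_{23}|$. Thus each class of such triples, and each class of broad tuples, contributes
\begin{equation}\label{weight}
O\big((\sigma N)^{-3}\big).
\end{equation}

We also have $0<|d_{12}+d_{23}+d_{31}|\ll\sigma^3N$. If the $d_{ij}$ have greatest common divisor $g$, they belong to $s(g)$ classes. The number of classes of triples is therefore
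$$\ll\sum_gs(g)g^{-3}(\sigma N)^2\sigma^3N\ll\sigma^5N^3 .$$
Together with \eqref{jarnik} this gives $\sum_\tau\E b_\tau\ll\sigma^2(\sigma N^{1/3})^2$. This is $O(\sigma^{1/3})$ for $\sigma\le N^{-2/11}$.

\subsection{The remaining arcs}
Let $\sigma\ge N^{-2/11}$. After a rotation, a broad tuple has angles $\sigma t_i$, where the $t_i$ are bounded and separated in terms of $K$. Its lattice has covolume of order $Y=\sigma N$. Its plane $W$ is within $O(1/N)$ of
$$\langle\cos\sigma t,\ \sigma^{-1}\sin\sigma t\rangle\in\cM .$$
Let $\cK$ be the closure of the set of all the latter planes, over all levels. The limits as $\sigma\to0$ are the planes $\langle\one,t\rangle$, so $\cK$ is a compact subset of $\cM$. Put $\eps=C/Y\ll\sigma^{9/2}$, so that $d(W)\le\eps$. By \eqref{weight}, it suffices to show that there are $O(\sigma^{c_1}Y^3)$ lattices.

If $\sigma\gg_K1$, then $W$ contains no sign vector for large $N$, and Lemma \ref{lem:pairs} gives the bound.

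Now let $\sigma$ be small. Since $t^2\notin\langle\one,t\rangle$, we have $\dist(\one,W)\asymp\sigma^2$. The sign vectors other than $\pm\one$ are at distance $\gg1$ from $W$. Choose a reduced basis $u,v$ with $u\sim U\ll\sqrt Y$, and put $V=CY/U$. Then $\xi(u)\asymp|\one^\perp|\gg\sigma^2$, so $\xi(u)\ge\eps^{1/2}$. The angle between $v^\perp$ and $\R\one^\perp$ is of order $\sigma^2/\xi(u)$, while
$$\delta_u^{1/2}\ll\sigma^{1/4}\cdot\sigma^2/\xi(u).$$

As in Lemma \ref{lem:pairs}, we have $v\in\mathcal B(1,1)$ along an arc of length $\delta_u^{1/2}$. Let $\Omega_u$ be the union of these arcs. It satisfies the hypothesis of Proposition \ref{prop:tail} with $\eta=\sigma^{1/250}$, and
$$|\Omega_u|\ll\min\big(1,\sigma^2/\xi(u)\big)\le\sigma^{1/50}\xi(u)^{-1/100}.$$
By \eqref{tail} and \eqref{Thetasum}, the number of pairs $u,v$ is
$$\ll\big(\sigma^{1/250}+\sigma^{c/250}\big)\cN(U,V,\eps).$$
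The sum of $\cN(U,V,\eps)$ over dyadic $U\ll\sqrt Y$ is $O(Y^3)$. Since $c$ is absolute, this proves \eqref{broad}.

\subsection{Summing over the levels}
Call an arc $\tau'\subset\tau$ of the next level \emph{heavy} if $f_{\tau'}\ge f_\tau/(2K)$. Heavy arcs contain at least half of the points of $\tau$. If there are ten or more of them, then $b_\tau\ge(f_\tau/2K)^5$. Otherwise one of them contains at least $f_\tau/18$ points.

Put $D_j=\sum_\tau\E[f_\tau^5\,1_{f_\tau\ge2}]$, the sum being over level $j$. We bound the terms with $f_\tau\le36$ by a multiple of $f_\tau(f_\tau-1)$. Then \eqref{broad} gives
$$D_j\le O_K(K^{-jc_1})+18^5D_{j+1}\qquad(K^{-j}\ge N^{-1/3}).$$
At the first level with $K^{-j}<N^{-1/3}$ we have $D_j\ll K^{-j}$, by \eqref{jarnik} and \eqref{broad}. Choose $K$ with $K^{c_1}\ge2\cdot18^5$. Downward induction gives $D_j\ll K^{-jc_1}$ at all these levels. In particular, the total number $f$ of points satisfies $\E f^5\ll1$.

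The number of $5$-tuples having two points in a common arc of level $j$ is
$$\ll f^4\max_\tau f_\tau1_{f_\tau\ge2}.$$
By H\"older's inequality its mean is $O(K^{-jc_1/5})$. Two angles at distance at most $K^{-j}$ lie in a common arc, either of our grid or of the grid shifted by half an arc. Letting $j\to\infty$ proves Proposition \ref{prop:close}, and with it Theorem \ref{thm:main}. \qed

\section{Proof of Corollary \ref{cor:gaps}}

Let $G=3.11$, and let $Y$ be the number of eigenvalues in $[E,E+G]$. The polynomial
$$P(k)=(k-1)(k-3)(k-4)(k-7)(k-8)$$
is non-negative at the positive integers, and $P(0)=-672$. By \eqref{moments}, the $n$-th factorial moment of $Y$ tends to $G^n$ for $n\le5$. Therefore
$$\E P(Y)\longrightarrow G^5-13G^4+82G^3-306G^2+672G-672=-0.368\ldots$$

Let $\rho_N(Q)$ be the proportion of $E\in[N,2N]$ with $Y=0$. It follows that
$$\liminf_{N\to\infty}\int\rho_N(Q)\,\omega(Q)\dd Q\ge\frac1{2000}$$
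for every continuous, compactly supported probability density $\omega$. Since $0\le\rho_N\le1$, Fatou's lemma gives $\int(\limsup\rho_N)\,\omega\dd Q\ge1/2000$ for all such $\omega$. Hence $\limsup\rho_N(Q)\ge1/2000$ for almost every $Q$. Each such torus has infinitely many gaps of length at least $G$. \qed

\end{document}
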